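# Boundary quotients and the Martin boundary for the $p$-Laplacian in NTA domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge n$. We prove that the quotient of two positive $p$-harmonic functions vanishing on a portion of the boundary of a bounded NTA domain in $\mathbb R^n$ is continuous up to that portion, and that the $p$-Martin boundary of the domain is its topological boundary. For $p=n$ this identifies the conformal Martin boundary. We use an annulus estimate and a concatenation technique resembling those of [PS, LMR], and no lower bound on the gradient.

## 1. Introduction

This paper deals with positive solutions of
$$\Delta_pu=\operatorname{div}\big(|\nabla u|^{p-2}\nabla u\big)=0 \tag{1.1}$$
in a non-tangentially accessible (NTA) domain $D\subset\mathbb R^n$. We address two questions. If two solutions $u,v$ vanish on a portion of $\partial D$, does $u/v$ have limits there? Given $\xi\in\partial D$, is there only one solution, up to a factor, that vanishes on $\partial D\setminus\{\xi\}$? The second question is the *$p$-Martin boundary problem*.

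For $p=2$ both answers are positive [JK]. For $p\neq2$, the method of Lewis and Nyström [LN] rests on the estimate
$$|\nabla u|\approx u/\operatorname{dist}(\cdot,\partial D) \tag{1.2}$$
near a Lipschitz or a flat boundary. In an NTA domain, critical points may accumulate at the boundary. There the linearization of (1.1) degenerates, and the usual strong comparison argument is lost.

We answer both questions for $p\ge n$ by a scheme resembling one in the boundary theory of Tug of War games. Lewicka, Manfredi and Ricciotti [LMR], following Peres and Sheffield [PS], derive a scale invariant annulus estimate from the exterior corkscrew condition, and then *concatenate* strategies across nested balls. Here an annulus estimate yields polynomial decay of $u$, and we concatenate estimates for $h=\log(u/v)$ across the level sets of $u$.

Heuristically, a token placed at a noncritical point can be steered to a fixed compact set, where the gradient is bounded below, without leaving its component of the noncritical set. It follows that the number of components is bounded. If $h$ is not constant, a rescaling limit has strictly more components, and this gives a contradiction.

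### 1.1. The results and the plan of the proof

A *Martin function with pole* $\xi\in\partial D$ is a positive $p$-harmonic function in $D$ that vanishes continuously on $\partial D\setminus\{\xi\}$, and also at infinity if $D$ is unbounded.

**Theorem 1.1.** *Let $D\subset\mathbb R^n$ be a bounded NTA domain and let $n\le p<\infty$. There is $r_0>0$, and for every $\epsilon>0$ there is $\vartheta\in(0,1)$, with the following property. Let $\xi\in\partial D$ and $0<R\le r_0$. If $u,v$ are positive and $p$-harmonic in $D\cap B_R(\xi)$ and vanish continuously on $\partial D\cap B_R(\xi)$, then*
$$\operatorname*{osc}_{D\cap B_{\vartheta R}(\xi)}\log\frac uv\le\epsilon .$$
*In particular, $u/v$ extends to a positive continuous function on $\bar D\cap B_R(\xi)$.*

**Theorem 1.2.** *Let $D$ and $p$ be as above, and fix $x_0\in D$.*

(i) *For every $\xi\in\partial D$ there is exactly one Martin function $K_\xi$ with pole $\xi$ and $K_\xi(x_0)=1$. It is minimal: every positive $p$-harmonic minorant of $K_\xi$ is a multiple of $K_\xi$.*

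(ii) *The map $\xi\mapsto K_\xi$ is injective, and continuous for locally uniform convergence.*

(iii) *For $y\in D\setminus\{x_0\}$, let $G_y$ be positive and $p$-harmonic in $D\setminus\{y\}$ and vanish continuously on $\partial D$. Then $G_y/G_y(x_0)\to K_\xi$ locally uniformly as $y\to\xi$.*

Thus the $p$-Martin boundary of $D$ is homeomorphic to $\partial D$. The modulus of continuity in Theorem 1.1 comes from compactness, and we do not claim that it is of Hölder type. The range $p<n$ is not treated.

Part I contains the estimates at a single scale, the main one being a Hardy inequality with the degenerate weight of the linearized equation. The assumption $p\ge n$ enters through Lemma 3.2. Part II carries out the concatenation. In Part III we prove a Liouville theorem by counting components and deduce both theorems from it.

### 1.2. Notation and standard estimates

We write $B_r=B_r(0)$ and $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus D)$. A domain $D\subsetneq\mathbb R^n$, bounded or not, is *$M$-NTA* if:

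- any $x,y\in D$ are joined in $D$ by a curve of length at most $M|x-y|$, each point $z$ of which splits it into two arcs, the shorter having length at most $Md(z)$;
- for all $\xi\notin D$ and $r>0$, the set $B_r(\xi)\setminus D$ contains a ball of radius $r/M$.

The bounded domains with these properties for some $M$ are the NTA domains of [JK]. If $\xi\in\partial D$ and $4r<\operatorname{diam}D$, the first condition provides a point $a_r(\xi)\in\partial B_r(\xi)$ with $d(a_r(\xi))\ge r/(2M)$.

Since $p=n=2$ is covered by [JK], we assume $p\ge n\ge2$ and $p>2$. Unless indicated otherwise, constants depend only on $n,p,M$ and on the bound $H$ in Definition 2.2. Solutions are extended by zero across the part of $\partial D$ where they vanish, and these extensions are $p$-subharmonic. Besides the comparison principle [HKM], we use the following known facts.

**(F1)** *Interior estimates* [HKM, Le]. If $u>0$ is $p$-harmonic in $B_{2r}(x)$, then in $B_r(x)$ we have $u\approx u(x)$ and $r|\nabla u|+r^{1+\alpha_0}[\nabla u]_{\alpha_0}\le Cu(x)$, for some $\alpha_0\in(0,1)$. Moreover, $u$ is smooth where $\nabla u\ne0$.

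**(F2)** *Harnack chains.* If $|x-y|,d(x),d(y)\le r$, then $u(y)\le C\big(r/\min\{d(x),d(y)\}\big)^Nu(x)$. Here $u$ need only be positive and $p$-harmonic in the balls $B_{d(z)/2}(z)$ centered on the curve joining $x$ and $y$.

**(F3)** *The Carleson estimate* [AS], combined with (F2). There is $L\ge8$ such that, if $\xi\in\partial D$, $Lr\le\operatorname{diam}D$, and $u>0$ is $p$-harmonic in $D\cap B_{Lr}(\xi)$ and vanishes on $\partial D\cap B_{Lr}(\xi)$, then
$$\sup_{B_r(\xi)}u\le C\big(r/d(x)\big)^Nu(x)\qquad\text{for all }x\in D\cap B_r(\xi).$$

**(F4)** *Hardy's inequality* [An]. We have $\int\phi^2d^{-2}\le C\int|\nabla\phi|^2$ for all $\phi\in\operatorname{Lip}_c(D)$.

**(F5)** *The boundary Harnack inequality* [Ha]. For a bounded NTA domain there are $r_0,C_0>0$, depending on $D$ and $p$, such that any $u,v$ as in Theorem 1.1 satisfy $\operatorname{osc}_{D\cap B_{R/C_0}(\xi)}\log(u/v)\le C_0$. We take $r_0\le\operatorname{diam}D$ and $C_0\ge1$.

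### 1.3. Earlier work on boundary quotients

Lewis and Nyström [LN] proved Hölder continuity of $u/v$ in Lipschitz domains for $1<p<\infty$, and identified the $p$-Martin boundary of convex and of $C^1$ domains. Sufficiently flat Reifenberg domains are treated in [LLN]. The conformal Martin boundary, which is the case $p=n$, was introduced in [HST] and studied for John and uniform domains in [AS].

The closest result is the recent theorem (F5) of Hara, valid in uniform domains for all $1<p<\infty$. When $p=2$, such a bound improves to continuity because $u-\lambda v$ is again a solution. That step is unavailable for $p\ne2$.

Several of our tools have known origins. The test functions in Lemma 3.1 are those of Picone's inequality, as in [Li]. Lemma 3.2 is a form of the observation in [LNV] that $\log|\nabla u|$ is a subsolution of the linearized equation when $p\ge n$. Poincaré inequalities with weight $|\nabla u|^{p-2}$, and the components of the noncritical set, were studied in [DS] for equations with a positive source. Iteration over level sets with summable errors is the box method of [BB, Ai].

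**PART I: Estimates at a single scale**

## 2. The annulus estimate and compactness of pairs

We begin with an analytic analogue of the annulus walk in [LMR].

**Lemma 2.1.** *There is $\gamma\in(0,1)$ such that the following holds in every $M$-NTA domain.*

(i) *If $\xi\in\partial D$, and $u>0$ is $p$-harmonic in $D\cap B_R(\xi)$ and vanishes on $\partial D\cap B_R(\xi)$, then*
$$\sup_{B_r(\xi)}u\le C(r/R)^\gamma\sup_{B_R(\xi)}u\qquad\text{for }0<r<R. \tag{2.1}$$

(ii) *If $u$ is a Martin function with pole $0$ and $U(r)=\sup_{\mathbb R^n\setminus B_r}u$, then*
$$U(R)\le C(r/R)^\gamma U(r)\qquad\text{for }0<r<R, \tag{2.2}$$
$$C^{-1}\Big(\frac{d(x)}{|x|}\Big)^NU\Big(\frac{|x|}8\Big)\le u(x)\le C\Big(\frac{d(x)}{|x|}\Big)^\gamma U\Big(\frac{|x|}2\Big)\qquad\text{for }x\in D. \tag{2.3}$$
*In particular, $u$ is unbounded near $0$.*

*Proof.* **1.** Let $w\ge0$ be continuous and $p$-superharmonic in $B_{3\rho}(y)$. Comparison with the radial solution $x\mapsto\int_{|x-y|/\rho}^3s^{(1-n)/(p-1)}\,ds$ gives
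$$\inf_{B_{2\rho}(y)}w\ge\theta_0\inf_{B_\rho(y)}w,\qquad\theta_0=\theta_0(n,p)>0.$$
Apply this to $w=\sup_{B_{2r}(\xi)}u-u$ along a chain of balls of radius $r/(4M)$, leading from an exterior ball in $B_r(\xi)$ to any point of $B_r(\xi)$. We get $\sup_{B_r(\xi)}u\le(1-c)\sup_{B_{2r}(\xi)}u$, which implies (2.1).

For (2.2), note that an exterior ball of radius $R/M$ in $B_R$ has its center outside $B_{R/M}$. Join that center to any point of $\partial B_R$, first radially and then along the sphere, by balls of radius $R/(6M)$. Taking $w=U(R/(2M))-u$ gives $U(R)\le(1-c)U(R/(2M))$.

**2.** The upper bound in (2.3) is trivial if $d(x)\ge|x|/8$. Otherwise it follows from (2.1) in the ball of radius $|x|/4$ about a boundary point nearest to $x$.

For the lower bound, put $r=|x|/8$. By the maximum principle, $U(r)=u(y)$ for some $y\in\partial B_r$. There is $y'\in B_{2r}$ with $d(y')\ge cr$ and $u(y)\le Cu(y')$. Indeed, we take $y'=y$ if $d(y)\ge r/(4L)$, and otherwise apply (F3) with radius $r/(2L)$ at a boundary point nearest to $y$. It remains to apply (F2) to $x$ and $y'$. ∎

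The next definition lets us treat both theorems together. The constant $L_*=L_*(n,p,M)\ge8L$ is fixed in Lemma 4.1.

**Definition 2.2.** Let $D$ be $M$-NTA with $0\in\partial D$. We call $(u,v)$:

- a *regular pair* if $u,v$ are positive and $p$-harmonic in $\mathcal O=D\cap B_R$ and vanish on $\partial D\cap B_R$, where $L_*\le R\le\operatorname{diam}D\le\infty$. We then set $V_\lambda=B_\lambda$;
- a *singular pair* if $u,v$ are Martin functions in $\mathcal O=D$ with pole $0$, and $\operatorname{diam}D\ge L_*$. We then set $V_\lambda=\mathbb R^n\setminus\bar B_{1/\lambda}$.

In both cases we require that $h=\log(u/v)$ satisfy $|h|\le H$ in $\mathcal O$. A pair is *global* if it is singular, or regular with $R=\infty$.

We always divide $u$ and $v$ by a common factor so that $\sup_{V_1}u=1$. Put $\hat d(x)=\min\{d(x),1/|x|\}$. For both types, (F3) and Lemma 2.1 give
$$u\ge C^{-1}d^N\ \text{ in }D\cap\{\tfrac12\le|x|\le2\},\qquad u\le C\hat d^{\,\gamma}\ \text{ in }D\cap V_3. \tag{2.4}$$
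Test (1.1) with $(u-\epsilon)_+\zeta^p$, where $\zeta=1$ in $V_2$ and $\zeta=0$ outside $V_{5/2}$, and let $\epsilon\to0$. Doing the same for $v$, we obtain
$$\int_{D\cap V_2}|\nabla u|^p+|\nabla v|^p<\infty. \tag{2.5}$$

**Lemma 2.3.** *Let $(u_j,v_j)$ be regular pairs in domains $D_j$ with $R_j\to\infty$, or singular pairs with $\operatorname{diam}D_j\to\infty$. Along a subsequence, the distance functions $d_j$ converge locally uniformly to the distance function of an unbounded $M$-NTA domain $D$, and $(u_j,v_j)$ converges in $C^1_{loc}(D)$ to a global pair of the same type.*

*Proof.* Let $d$ be a subsequential limit of $d_j$, and set $D=\{d>0\}$. The curves and the exterior balls in the NTA condition have subsequential limits with the same constant $M$. The limits of the points $a_r(0)$ show that $D$ is unbounded and that $0\in\partial D$.

By (2.4) and (F2), the functions $u_j,v_j$ are bounded above and away from zero on compact subsets of $D$. So (F1) gives $C^1_{loc}$ convergence to positive solutions. Their boundary values, and their decay at infinity in the singular case, follow by passing to the limit in (F3) and (2.1)–(2.3). ∎

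## 3. The linearized equation and the critical set

For a given pair, define
$$P=\frac{\nabla u}u,\qquad Q=\frac{\nabla v}v,\qquad\sigma=d\,(|P|+|Q|),\qquad W=u^p(|P|+|Q|)^{p-2}.$$
The open set $\mathcal N=\{x\in\mathcal O:\sigma(x)>0\}$ is the *noncritical set*. Note that $\sigma$ is invariant under dilations, and that $\nabla h=P-Q$ vanishes off $\mathcal N$.

By (F1), $\sigma\le C$ in $D\cap V_3$. Also, for every $s>0$ there is $\theta(s)\in(0,1/8)$ such that
$$x\in D\cap V_3,\ \ \sigma(x)\ge s\quad\Longrightarrow\quad s/2\le\sigma\le C\ \text{ in }B_{\theta(s)d(x)}(x). \tag{3.1}$$

**Lemma 3.1.** *There is a symmetric matrix field $\mathbf B$, with eigenvalues comparable to $W$, such that $\operatorname{div}(\mathbf B\nabla h)\ge0$ weakly in $\mathcal O$. Consequently, for $k\in\mathbb R$, $\varphi=(h-k)_+$ and $\eta\in\operatorname{Lip}_c(\mathcal O)$:*
$$\int W|\nabla(\varphi\eta)|^2\le C\int W\varphi^2|\nabla\eta|^2. \tag{3.2}$$

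*Proof.* Let $0\le\Psi\in\operatorname{Lip}_c(\mathcal O)$. Test the equation for $u$ with $u\Psi$, test the one for $v$ with $u^pv^{1-p}\Psi$, and subtract:
$$\int u^p\big(|P|^{p-2}P-|Q|^{p-2}Q\big)\cdot\nabla\Psi=-\int u^p\big(|P|^p-p|Q|^{p-2}Q\cdot P+(p-1)|Q|^p\big)\Psi .$$
The right hand side is nonpositive by Young's inequality. Let $\mathbf B$ be $u^p$ times the average, over the segment from $Q$ to $P$, of the derivative of $z\mapsto|z|^{p-2}z$. The left hand side then equals $\int\mathbf B\nabla h\cdot\nabla\Psi$. The choice $\Psi=\varphi\eta^2$ gives (3.2). ∎

The field $\mathbf B$ is locally uniformly elliptic in $\mathcal N$. Hence $h$ obeys the strong maximum principle on each component of $\mathcal N$ [GT, Theorem 8.19].

**Lemma 3.2.** *Let $u$ be $p$-harmonic in $\mathcal O$ and let $q=|\nabla u|$. For all $\alpha>0$ and $\phi\in\operatorname{Lip}_c(\mathcal O)$:*
$$\alpha^2\int_{\{q>0\}}q^{p-4+\alpha}|\nabla q|^2\phi^2\le4(p-1)^2\int q^{p-2+\alpha}|\nabla\phi|^2. \tag{3.3}$$

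*Proof.* In $\{q>0\}$ put $A=I+(p-2)q^{-2}\nabla u\otimes\nabla u$. Each partial derivative $u_k$ solves $\operatorname{div}(q^{p-2}A\nabla u_k)=0$ there. At a given point, choose coordinates with $\nabla u=qe_1$. The chain rule applied to $q^\alpha/\alpha$ yields
$$\operatorname{div}\big(q^{p-3+\alpha}A\nabla q\big)=q^{p-4+\alpha}\Big((p-1)(\alpha-1)u_{11}^2+(p-2+\alpha)\sum_{k>1}u_{1k}^2+\sum_{i,k>1}u_{ik}^2\Big).$$
The equation reads $\sum_{k>1}u_{kk}=-(p-1)u_{11}$. Since $p\ge n$, it follows that
$$\sum_{i,k>1}u_{ik}^2\ge\frac{(p-1)^2}{n-1}u_{11}^2\ge(p-1)u_{11}^2 .$$
As $|\nabla q|^2=\sum_ku_{1k}^2$, we conclude that
$$\operatorname{div}\big(q^{p-3+\alpha}A\nabla q\big)\ge\alpha\,q^{p-4+\alpha}|\nabla q|^2 .$$

Test this with $g(q)\phi^2$, where $0\le g\le1$ is Lipschitz, nondecreasing, and zero near $0$. The term containing $g'$ has a favorable sign, so
$$\alpha\int g(q)q^{p-4+\alpha}|\nabla q|^2\phi^2\le2(p-1)\int g(q)q^{p-3+\alpha}|\nabla q||\phi||\nabla\phi| .$$
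Apply the Cauchy–Schwarz inequality and let $g$ increase to $1$ on $(0,\infty)$. ∎

We next show that the critical set can be cut out at no cost in energy.

**Lemma 3.3.** *There are locally Lipschitz functions $\chi_j:\mathcal O\to[0,1]$, each vanishing in a neighborhood of $\mathcal O\setminus\mathcal N$, such that $\chi_j\to1$ pointwise in $\mathcal N$ and $W|\nabla\chi_j|^2\to0$ in $L^1_{loc}(\mathcal O)$.*

*Proof.* Let $g_i(s)$ equal $0$ for $\log s\le-2^{i+1}$, equal $1$ for $\log s\ge-2^i$, and be linear in $\log s$ in between. With $\alpha=2^{-i}$, we have $g_i'(s)=\alpha/s$ and $s^\alpha\ge e^{-2}$ on the transition interval. By (3.3), the functions $q^{p-2}|\nabla g_i(q)|^2$ are bounded in $L^1_{loc}$, uniformly in $i$.

The transition intervals do not overlap. Thus $\bar g_j=\frac1j\sum_{i=j+1}^{2j}g_i$ satisfies $q^{p-2}|\nabla\bar g_j(q)|^2\to0$ in $L^1_{loc}$, both for $q=|\nabla u|$ and for $q=|\nabla v|$. Since $W$ is locally comparable to $\max\{|\nabla u|,|\nabla v|\}^{p-2}$, we may take $\chi_j=\bar g_j(\max\{|\nabla u|,|\nabla v|\})$. ∎

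## 4. A Hardy inequality with the degenerate weight

Testing (1.1) with $u\psi^2$ gives
$$\int|\nabla u|^p\psi^2\le4\int u^2|\nabla u|^{p-2}|\nabla\psi|^2. \tag{4.1}$$
Together with the same bound for $v$, this controls $\int W\sigma^2d^{-2}\psi^2$. We need to replace $\sigma^2$ by a small power of $\sigma$. Fix
$$b=2+\frac{n+p}\gamma,\qquad\kappa=p+Nb,\qquad\beta=\frac{2(p-2)}{\kappa-2}\in(0,2). \tag{4.2}$$

**Lemma 4.1.** *If $L_*$ is large enough, then every pair satisfies*
$$\int W\sigma^\beta d^{-2}\psi^2\le C\int W|\nabla\psi|^2\qquad\text{for all }\psi\in\operatorname{Lip}_c(D\cap V_3).$$

*Proof.* **1.** Put $W_u=u^2|\nabla u|^{p-2}$ and $\sigma_u=d|\nabla u|/u$, and likewise for $v$. Since $u\approx v$, we have $W\approx W_u+W_v$ and $W\sigma^\beta\approx W_u\sigma_u^\beta+W_v\sigma_v^\beta$. It therefore suffices to prove the inequality for $W_u$ and $\sigma_u$.

Let $f=|\nabla u|^{(p-2+\beta)/2}$. Apply (F4) to $(f-\epsilon)_+\phi$, use (3.3) with $\alpha=\beta$, and let $\epsilon\to0$. We get
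$$\int f^2\phi^2d^{-2}\le C_1\int f^2|\nabla\phi|^2\qquad\text{for }\phi\in\operatorname{Lip}_c(\mathcal O), \tag{4.3}$$
with $C_1=C_1(n,p,M)\ge1$. Set $\Lambda=2\sqrt{C_1}$.

**2.** Consider a nonempty layer $E_t=\{x\in D\cap V_3:\ t/2<u(x)<2t\}$. We construct a Lipschitz function $\tilde d$ such that, uniformly in $t$,
$$\tilde d\approx d\quad\text{and}\quad|\nabla\tilde d|/\tilde d\le1/(\Lambda d)\qquad\text{a.e. in }E_t. \tag{4.4}$$
Let $e=\operatorname{dist}(\cdot,\{u\ge Tt\})$, with $T$ a large constant, and let $x\in E_t$ have a nearest boundary point $\xi$. By (F1), $e(x)\ge d(x)/2$. Put $\Lambda_1=L(\Lambda+1)+2$. Applying (F3) at $\xi$ with radius $(\Lambda+1)d(x)$, we fix $T$ so large that
$$e(x)\ge\Lambda d(x)\quad\text{if the pair is regular, or if it is singular and }|x|\ge\Lambda_1d(x). \tag{4.5}$$

Next, $e(x)\le Cd(x)$. Indeed, by (2.1), $u$ exceeds $Tt$ somewhere in $B_{C'd(x)}(\xi)$ for a constant $C'=C'(T)$. The only exception occurs when the closure of this ball contains the pole, near which $u$ is unbounded. For regular pairs, $d(x)<3$, and we choose $L_*$ so that all the balls just used lie in $B_{L_*}$.

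For a regular pair we take $\tilde d=e$. For a singular pair, let $\delta_t=\sup_{E_t}d$, which is finite by (2.4). Suppose that $x\in E_t$ and $|x|<\Lambda_1d(x)$. Then $U(|x|)\le Ct$ by (2.3). By (2.2), every $y\in E_t$ satisfies $d(y)\le|y|\le C|x|$. Hence $e(x)\ge d(x)/2\ge c_1\delta_t$ for a constant $c_1>0$.

Set $\tilde d=\min\{e,c_1\delta_t\}$. Then $\tilde d\approx d$ in $E_t$. Its gradient vanishes a.e. on $\{e\ge c_1\delta_t\}$, while (4.5) applies on the rest of $E_t$. This proves (4.4).

**3.** Let $\psi$ be supported in $E_t$, and take $\phi=\tilde d^{\beta/2}\psi$ in (4.3). By (4.4),
$$\int f^2\tilde d^\beta d^{-2}\psi^2\le2C_1\int f^2\tilde d^\beta|\nabla\psi|^2+\frac12\int f^2\tilde d^\beta d^{-2}\psi^2 .$$
In $E_t$ we have $t^{2-\beta}f^2\tilde d^\beta\approx W_u\sigma_u^\beta\le CW_u$, so the desired inequality holds for such $\psi$.

For general $\psi$, choose a smooth $g$ supported in $(1/2,2)$ with $\sum_{j\in\mathbb Z}g(2^js)^2=1$ for $s>0$. Summing the inequalities for the functions $g(2^ju)\psi$ gives
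$$\int W_u\sigma_u^\beta d^{-2}\psi^2\le C\int W_u|\nabla\psi|^2+C\int|\nabla u|^p\psi^2,$$
and (4.1) ends the proof. ∎

**Corollary 4.2.** *Let $\Omega$ be a union of components of $\mathcal N$, and let $\varphi=(h-k)_+$. Then*
$$\int_\Omega W\sigma^\beta d^{-2}\varphi^2\eta^2\le C\int_\Omega W\varphi^2|\nabla\eta|^2\qquad\text{for all }\eta\in\operatorname{Lip}_c(D\cap V_3). \tag{4.6}$$

*Proof.* With the integrals taken over $\mathcal O$, this follows from Lemma 4.1 and (3.2). Apply that inequality to the Lipschitz function $\eta\chi_j\mathbf 1_\Omega$. Then let $j\to\infty$, using Lemma 3.3 and Fatou's lemma. ∎

**PART II: Concatenation across the level sets**

## 5. One step between two consecutive levels

In this part, $\Omega$ is any union of components of $\mathcal N$. We transfer an upper bound for $h$ from one level of $u$ to the next. The bound is assumed only where $\sigma$ is not small, and the loss is proportional to the gap $m-k$.

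**Lemma 5.1.** *There is $c_0>0$ with the following property. Let $0<t\le1$, $1\le\lambda<\lambda+\ell\le2$ and $k\le m$. Assume that*
$$h\le m\ \text{ in }\Omega\cap V_2,\qquad h\le k\ \text{ in }\Omega\cap V_{\lambda+\ell}\cap\{u\ge t,\ \sigma\ge c_0\}.$$
*Then every $x\in\Omega\cap V_\lambda$ with $t/2\le u(x)\le t$ and $\sigma(x)\ge s>0$ satisfies*
$$h(x)\le k+C(s)\,t\,\ell^{-\kappa}(m-k).$$

*Proof.* **1.** Choose $0\le\zeta\le1$ equal to $1$ in $V_{\lambda+\ell/2}$ and to $0$ outside $V_{\lambda+\ell}$, with $|\nabla\zeta|\le C/\ell$. Its gradient is supported in $\{1/2\le|x|\le2\}$. Put
$$\omega=\min\{1,t/u\}^{(p+b)/2},\qquad z_\epsilon=\min\{1,(u/\epsilon-1)_+\},\qquad\eta=z_\epsilon\,\omega\,\zeta^{\kappa/2}.$$
By (2.4), $\eta$ is admissible in (4.6). The left hand side of (4.6) is the finite quantity
$$I_\epsilon=\int_\Omega u^pd^{-p}\sigma^{p-2+\beta}\varphi^2z_\epsilon^2\omega^2\zeta^\kappa,\qquad\varphi=(h-k)_+ .$$
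We estimate the three contributions to the right hand side.

*The term with $\nabla\omega$.* This gradient vanishes a.e. on $\{u\le t\}$ and satisfies $|\nabla\omega|\le C\omega\sigma/d$. At points of $\Omega$ where $u>t$ and $\varphi\zeta\ne0$, the hypothesis forces $\sigma<c_0$. So the contribution is at most $Cc_0^{2-\beta}I_\epsilon$. We fix $c_0$ so that it is at most $I_\epsilon/4$.

*The term with $\nabla\zeta$.* By (4.2), $(p-2)\kappa/(\kappa-2)=p-2+\beta$. Young's inequality gives, for every $\mu>0$,
$$\sigma^{p-2}\zeta^{\kappa-2}(d|\nabla\zeta|)^2\le\mu\,\sigma^{p-2+\beta}\zeta^\kappa+C_\mu(d|\nabla\zeta|)^\kappa .$$
On the support of $\nabla\zeta$, (2.4) yields $u^p\omega^2\le t^{p+b}u^{-b}\le Ct^{p+b}d^{-Nb}$. Since $\kappa=p+Nb$, the contribution is at most
$$\frac{I_\epsilon}4+C(m-k)^2\int_Du^p\omega^2d^{\kappa-p}|\nabla\zeta|^\kappa\le\frac{I_\epsilon}4+C(m-k)^2t^{p+b}\ell^{-\kappa}.$$

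*The term with $\nabla z_\epsilon$.* It is at most $C(m-k)^2\int_{V_2\cap\{0<u<2\epsilon\}}(|\nabla u|^p+|\nabla v|^p)$, which tends to $0$ by (2.5).

Altogether,
$$I:=\lim_{\epsilon\to0}I_\epsilon\le C(m-k)^2t^{p+b}\ell^{-\kappa}. \tag{5.1}$$

**2.** Let $B=B_\rho(x)$ with $\rho=\theta(s)\min\{d(x),\ell\}$. By (3.1), $B\subset\Omega$, and the ellipticity ratio of $\mathbf B$ in $B$ is bounded in terms of $s$. In $B$ we also have $\zeta=1$, $u\approx t$ and $\omega\approx1$. The local maximum principle [GT, Theorem 8.17] gives
$$\varphi(x)^2\le C(s)\rho^{-n}\int_B\varphi^2\le C(s)\rho^{-n}t^{-p}d(x)^pI .$$
By (2.4), $ct^{1/\gamma}\le d(x)\le|x|\le Ct^{-1/\gamma}$, so that $\rho\ge c(s)t^{1/\gamma}\ell$. With (5.1) we obtain
$$\varphi(x)^2\le C(s)(m-k)^2\,t^{\,b-(n+p)/\gamma}\ell^{-n-\kappa}\le C(s)(m-k)^2t^2\ell^{-2\kappa}.\qquad∎$$

## 6. Concatenating the steps

For $\delta>0$, define
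$$Z_\delta=\{x\in D\cap V_2:\ \hat d(x)\ge\delta,\ \sigma(x)\ge c_0\}.$$
This set lies in $\bar B_{1/\delta}$ and stays away from both the boundary and the critical set. In the next statement it is essential that $\delta$ does not depend on $s$.

**Theorem 6.1.** *For every $\epsilon\in(0,1)$ there is $\delta>0$, and for every $s>0$ there is $\tau=\tau(\epsilon,s)>0$, such that the following holds for all pairs. If $k\le m$ and*
$$h\le m\ \text{ in }\Omega\cap V_2,\qquad h\le k\ \text{ in }\Omega\cap Z_\delta,$$
*then $h(x)\le k+\epsilon(m-k)$ for all $x\in\Omega\cap V_1$ with $\sigma(x)\ge s$ and $\hat d(x)\le\tau$.*

*Proof.* With $C(s)$ from Lemma 5.1, set
$$S_j=\Omega\cap V_{1+1/j}\cap\{u\ge2^{-j},\ \sigma\ge c_0\},\qquad\epsilon_j(s)=C(s)2^{-j}\big(j(j+1)\big)^\kappa .$$
Choose $J\ge1$ with $\sum_{j\ge J}\epsilon_j(c_0)\le\epsilon/2$. By (2.4), there is $\delta=\delta(\epsilon)$ such that $S_J\subset Z_\delta$.

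Define $k_J=k$ and $k_{j+1}=k_j+\epsilon_j(c_0)(m-k_j)$. Then $k_j\le k+\frac\epsilon2(m-k)$ for all $j\ge J$. We claim that $h\le k_j$ in $S_j$. This holds for $j=J$. A point of $S_{j+1}$ either belongs to $S_j$, or is covered by Lemma 5.1 with $t=2^{-j}$, $\lambda=1+\frac1{j+1}$, $\ell=\frac1{j(j+1)}$ and $s=c_0$. The claim follows by induction.

Given $x$ as in the statement, choose $j$ with $2^{-j-1}\le u(x)\le2^{-j}$. If $\tau$ is small, (2.4) ensures that $j\ge J$ and $\epsilon_j(s)\le\epsilon/2$. A last application of Lemma 5.1 gives $h(x)\le k_j+\frac\epsilon2(m-k)$. ∎

Exchanging $u$ and $v$ leaves $\sigma$, $\mathcal N$ and $Z_\delta$ unchanged, so the theorem also applies to $-h$.

**PART III: The Liouville theorem and the boundary limits**

## 7. Counting the components of the noncritical set

**Theorem 7.1.** *For every global pair, $u/v$ is constant.*

*Proof.* **1.** For $j\ge1$, let $T_jx=x/j$ if the pair is regular, and $T_jx=jx$ if it is singular. Composing with $T_j^{-1}$ and normalizing, we obtain global pairs in $T_jD$. We denote the associated objects by $h_j$, $\mathcal N_j$ and $Z^j_\delta$, where $\delta$ corresponds to $\epsilon=1/2$ in Theorem 6.1.

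Let $\Omega$ be a component of $\mathcal N$, let $m=\sup_\Omega h$, and fix $x\in\Omega$. For large $j$, the point $T_jx$ lies in $V_1$. The value of $\sigma$ at $T_jx$ does not depend on $j$, while that of $\hat d$ tends to $0$. So for large $j$, Theorem 6.1 gives
$$h(x)\le\tfrac12(k+m)$$
whenever $k\le m$ is an upper bound for $h_j$ on $T_j\Omega\cap Z_\delta^j$. This set is therefore nonempty, and the supremum of $h_j$ over it is at least $2h(x)-m$. Since $x$ is arbitrary and the same applies to $-h$, we get
$$\sup_{T_j\Omega\cap Z_\delta^j}h_j\to\sup_\Omega h,\qquad\inf_{T_j\Omega\cap Z_\delta^j}h_j\to\inf_\Omega h. \tag{7.1}$$

**2.** By (3.1), two points of $Z_\delta^j$ in different components of $\mathcal N_j$ are at distance at least $\theta(c_0)\delta$. For any finite family of components of $\mathcal N$, all their images meet $Z^j_\delta\subset\bar B_{1/\delta}$ when $j$ is large. Hence the number of components of $\mathcal N$ is bounded in terms of $n,p,M,H$ only.

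**3.** Suppose that the theorem fails for some $M$ and $H$. Among the global pairs with these constants and with nonconstant $h$, choose one for which $\mathcal N$ has the largest number of components. Call them $\Omega_1,\dots,\Omega_\nu$.

Since $D$ is connected and $\nabla h=0$ off $\mathcal N$, the function $h$ is nonconstant on some component, say $\Omega_1$. Let $m_-<m_+$ be its infimum and supremum there, and put $\Omega_0=\Omega_1$. By Step 1, for large $j$ there are points $x_j^i\in T_j\Omega_i\cap Z_\delta^j$, $i=0,\dots,\nu$, such that
$$h_j(x_j^0)\to m_-,\qquad h_j(x_j^1)\to m_+ .$$
By Lemma 2.3, a subsequence of the rescaled pairs converges to a global pair, with associated $h_\infty$ and $\mathcal N_\infty$. We may also assume that $x_j^i\to x^i\in\mathcal N_\infty$. Let $\Omega^i$ be the component of $\mathcal N_\infty$ containing $x^i$.

Any $y\in\Omega^i$ lies in a compact connected subset of $\Omega^i$ that contains a neighborhood of $x^i$. By the $C^1_{loc}$ convergence, this subset lies in $\mathcal N_j$ and contains $x_j^i$ for large $j$. Thus
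$$y\in\Omega^i\quad\Longrightarrow\quad y\in T_j\Omega_i\ \text{ for all large }j. \tag{7.2}$$
It follows that $\Omega^0,\dots,\Omega^\nu$ are distinct, except that possibly $\Omega^0=\Omega^1$.

By (7.2) again, $h_\infty\le m_+$ in $\Omega^1$, with equality at $x^1$. The strong maximum principle gives $h_\infty\equiv m_+$ in $\Omega^1$. Since $h_\infty(x^0)=m_-$, we have $\Omega^0\ne\Omega^1$. So $h_\infty$ is nonconstant and $\mathcal N_\infty$ has at least $\nu+1$ components, contrary to the choice of $\nu$. ∎

## 8. Continuity of the quotient at the boundary

Theorem 7.1 controls rescalings of $h$ on compact subsets of the limit domain. Theorem 6.1 carries this control to the boundary.

*Proof of Theorem 1.1.* **1.** Take $r_0$ from (F5) and suppose that the claim fails. Then there are $\epsilon_0>0$, solutions $u_j,v_j$ in $D\cap B_{R_j}(\xi_j)$, and points $x_j,y_j\in D\cap B_{r_j}(\xi_j)$, such that $h_j=\log(u_j/v_j)$ satisfies
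$$h_j(x_j)-h_j(y_j)\ge2\epsilon_0,\qquad r_j/R_j\to0 .$$
After replacing $R_j$ by $R_j/C_0$ and multiplying $v_j$ by a constant, we have $|h_j|\le H:=C_0$.

We first move $x_j$ away from the critical set. Translate a boundary point nearest to $x_j$ to the origin, and dilate by $1/d(x_j)$. By Lemma 2.3, a subsequence converges to a global regular pair, and the images of $x_j$ converge to an interior point. The limiting quotient is constant by Theorem 7.1. The limit of $u_j$ is nonconstant, so it has a noncritical point.

In the original variables, we obtain $s>0$ and points $x_j'$ with
$$|x_j'-x_j|=O(r_j),\qquad\sigma_j(x_j')\ge s,\qquad h_j(x_j')-h_j(x_j)\to0 .$$
Along a further subsequence we find points $y_j'$ in the same way, decreasing $s$ if necessary. Then $h_j(x_j')-h_j(y_j')\ge\epsilon_0$ for large $j$.

**2.** Now translate $\xi_j$ to the origin and dilate by $(r_jR_j)^{-1/2}$. The images of $x'_j$ and $y'_j$ tend to $0$. By Lemma 2.3 and Theorem 7.1, a subsequence of $h_j$ converges to a constant $h_\infty$, locally uniformly in the limit domain.

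Fix $\epsilon\in(0,1)$ and take $\delta$ from Theorem 6.1. For large $j$, the sets $Z_\delta^j$ lie in a fixed compact subset of the limit domain, so $|h_j-h_\infty|\le\epsilon$ on them. Theorem 6.1, with $\Omega=\mathcal N_j$, $k=h_\infty+\epsilon$ and $m=k+2H$, gives
$$h_j(x_j')\le h_\infty+(1+2H)\epsilon .$$
Symmetrically, $h_j(y_j')\ge h_\infty-(1+2H)\epsilon$. Hence $\epsilon_0\le2(1+2H)\epsilon$, which is false for small $\epsilon$. ∎

## 9. Identification of the Martin boundary

*Proof of Theorem 1.2.* **1.** We may assume that $\xi=0$. Let $u,v$ be Martin functions with this pole, and let $h=\log(u/v)$. For small $r$, apply (F5) in balls of radius $r/2$ centered at boundary points near $\partial B_r$, and use (F2). This gives
$$|h-h(a_r(0))|\le C\qquad\text{on }D\cap\partial B_r,$$
with $C$ independent of $r$. By the comparison principle, the same bound holds in $D\setminus B_r$. Thus $|h-h(x_0)|\le2C$ in $D$. After a dilation, $(u,v)$ is a singular pair, and $u/v$ is constant by Theorem 7.1.

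This proves uniqueness. It also proves minimality, because a positive $p$-harmonic minorant of a Martin function is a Martin function with the same pole.

**2.** Let $r_j\to0$. Suppose that $u_j$ is positive and $p$-harmonic in $D\setminus\bar B_{r_j}$, vanishes on $\partial D\setminus\bar B_{r_j}$, and satisfies $u_j(x_0)=1$. The proof of (2.3) uses the solution only outside $B_{|x|/C}$, since an NTA curve joining two points outside $B_r$ stays outside $B_{r/(2M)}$. Therefore (2.3) holds for $u_j$ when $|x|\ge C'r_j$.

By (F1), (F2) and (2.3), every subsequence of $u_j$ has a further subsequence converging locally uniformly to a Martin function with pole $0$ and value $1$ at $x_0$. By Step 1, the whole sequence converges to that function.

**3.** Functions $G_y$ as in (iii) exist. Indeed, solve the Dirichlet problem in $D\setminus\bar B_\rho(y)$ with data $1$ on the sphere and $0$ on $\partial D$, normalize at $x_0$, and let $\rho\to0$ along a subsequence, using (F1), the maximum principle and (2.1).

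Step 2, applied to $G_{y_j}/G_{y_j}(x_0)$ with $y_j\to\xi$, proves the existence of $K_\xi$ and assertion (iii). Applied to $K_{\xi_j}$ with $\xi_j\to\xi$, it proves the continuity in (ii). Finally, $K_\xi$ is unbounded near $\xi$ by Lemma 2.1 and vanishes at every other boundary point, so $\xi\mapsto K_\xi$ is injective. ∎

## References

[Ai] H. Aikawa, *Boundary Harnack principle and Martin boundary for a uniform domain*, J. Math. Soc. Japan 53 (2001), 119–145.

[AS] H. Aikawa and N. Shanmugalingam, *Carleson-type estimates for $p$-harmonic functions and the conformal Martin boundary of John domains in metric measure spaces*, Michigan Math. J. 53 (2005), 165–188.

[An] A. Ancona, *On strong barriers and an inequality of Hardy for domains in $\mathbb R^n$*, J. London Math. Soc. 34 (1986), 274–290.

[BB] R. Bass and K. Burdzy, *A boundary Harnack principle in twisted Hölder domains*, Ann. of Math. 134 (1991), 253–276.

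[DS] L. Damascelli and B. Sciunzi, *Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations*, J. Differential Equations 206 (2004), 483–515.

[GT] D. Gilbarg and N. Trudinger, *Elliptic partial differential equations of second order*, Springer, 2001.

[Ha] T. Hara, *Boundary Harnack principle for $p$-harmonic functions on uniform domains*, arXiv:2612.00618.

[HKM] J. Heinonen, T. Kilpeläinen and O. Martio, *Nonlinear potential theory of degenerate elliptic equations*, Oxford University Press, 1993.

[HST] I. Holopainen, N. Shanmugalingam and J. Tyson, *On the conformal Martin boundary of domains in metric spaces*, Report Univ. Jyväskylä 83 (2001), 147–168.

[JK] D. Jerison and C. Kenig, *Boundary behavior of harmonic functions in non-tangentially accessible domains*, Adv. Math. 46 (1982), 80–147.

[LMR] M. Lewicka, J. Manfredi and D. Ricciotti, *Random walks and random Tug of War in the Heisenberg group*, arXiv:1811.04765.

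[Le] J. Lewis, *Regularity of the derivatives of solutions to certain degenerate elliptic equations*, Indiana Univ. Math. J. 32 (1983), 849–858.

[LLN] J. Lewis, N. Lundström and K. Nyström, *Boundary Harnack inequalities for operators of $p$-Laplace type in Reifenberg flat domains*, Proc. Sympos. Pure Math. 79 (2008), 229–266.

[LN] J. Lewis and K. Nyström, *Boundary behavior and the Martin boundary problem for $p$ harmonic functions in Lipschitz domains*, Ann. of Math. 172 (2010), 1907–1948.

[LNV] J. Lewis, K. Nyström and A. Vogel, *On the dimension of $p$-harmonic measure in space*, J. Eur. Math. Soc. 15 (2013), 2197–2256.

[Li] P. Lindqvist, *On the equation $\operatorname{div}(|\nabla u|^{p-2}\nabla u)+\lambda|u|^{p-2}u=0$*, Proc. Amer. Math. Soc. 109 (1990), 157–164.

[PS] Y. Peres and S. Sheffield, *Tug-of-war with noise: a game-theoretic view of the $p$-Laplacian*, Duke Math. J. 145 (2008), 91–120.
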